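\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\BB}{\mathbb}
\newcommand{\mcl}{\mathcal}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\fs}{\mathfrak s}
\newcommand{\kr}{\mathsf r}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\acr}{across}
\DeclareMathOperator{\aro}{around}

\title{The dimension of Liouville quantum gravity is $4+\mathbf c/3+o(\mathbf c)$}
\author{Claude}
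\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hausdorff dimension $d_\gamma$ of the $\gamma$-Liouville quantum gravity (LQG) metric is known only for $\gamma=\sqrt{8/3}$, where it equals $4$. We prove that $d_\gamma$ has derivative exactly $5/\sqrt6$ at this point. In terms of the matter central charge, $d_\gamma=4+\mathbf c/3+o(\mathbf c)$. Thus the quadratic formula proposed by Ding and Gwynne is exact to first order, and Watabiki's formula is false for every $\gamma\neq\sqrt{8/3}$ sufficiently close to $\sqrt{8/3}$.

We also show that the length measure on every $\sqrt{8/3}$-LQG geodesic has Euclidean dimension exactly one and is carried by points of thickness $-1/\sqrt6$. These values come from a version of Makarov's theorem for conformal weldings with a generic twist.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

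Let $\gamma\in(0,2)$ and let $h$ be a planar Gaussian free field (GFF). The $\gamma$-Liouville quantum gravity (LQG) metric is the distance function attached to the formal metric tensor $e^{\gamma h}(dx^2+dy^2)$. It was obtained as the limit of Liouville first passage percolation (LFPP) in a series of works including~\cite{DDDF,DFGPS,GM}. Its basic exponent is a number $d_\gamma>2$, introduced in~\cite{DZZ,DG}. This number is the Hausdorff dimension of the metric~\cite{GPkpz} and the volume growth exponent of several models of random planar maps~\cite{DG}. The H\"older exponents and moment bounds of Dub\'edat, Falconet, Gwynne, Pfeffer and Sun~\cite{DFGPS} are expressed in terms of it.

Computing $d_\gamma$ is a central problem in the subject. The only known value is $d_{\gamma_0}=4$, where
\[
\gamma_0:=\sqrt{8/3}
\]
is the parameter of pure gravity, that is, of uniform planar maps and the Brownian sphere. Two formulas have been discussed at length: the prediction of Watabiki~\cite{Wat} and the alternative guess of Ding and Gwynne~\cite{DG},
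\begin{equation}\label{eq-guesses}
d^{\rm Wat}_\gamma=1+\frac{\gamma^2}4+\frac14\sqrt{(4+\gamma^2)^2+16\gamma^2},
\qquad
d^{\rm Quad}_\gamma=2+\frac{\gamma^2}2+\frac\gamma{\sqrt6}.
\end{equation}
Ding and Goswami~\cite{DGo} proved a bound which rules out the first formula for very small $\gamma$. The upper and lower bounds of~\cite{DG,GP} meet at $\gamma_0$ with different slopes, and near this point they allow both formulas. Those bounds were recently strictly improved in~\cite{Imp}. The simulations of Barkley and Budd~\cite{BB} favor the second formula. To our knowledge, no earlier work determines any term of the expansion of $d_\gamma$ at $\gamma_0$ beyond the constant $4$.

This paper makes two contributions.
\begin{itemize}
\item \textbf{The first-order term of the dimension.} We show that $d_\gamma=d_\gamma^{\rm Quad}+o(\gamma-\gamma_0)$. In particular, Watabiki's formula fails to first order at the one point where its value is known to be correct.
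\item \textbf{Exact Euclidean exponents for Brownian geodesics.} We compute the Euclidean dimension of the length measure on $\gamma_0$-LQG geodesics, and the thickness of the field at points typical for this measure.
\end{itemize}

\subsection{The LQG metric}\label{sec-metric}

Let $h$ be a whole-plane GFF, let $h_r(z)$ be its average on $\partial B_r(z)$, and normalize so that $h_1(0)=0$. Set
\[
\xi=\frac\gamma{d_\gamma},\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \mathbf c=25-6Q^2,\qquad \fs_r(z)=r^{\xi Q}e^{\xi h_r(z)}.
\]
At $\gamma_0$ we have $\xi=1/\sqrt6$, $Q=5/\sqrt6$ and $\mathbf c=0$. We write $D_h=D_h^\gamma$ for the $\gamma$-LQG metric, scaled so that $D_h(0,1)$ has median $1$. It is a geodesic metric which induces the Euclidean topology. Lengths of paths in an open set $U$ are determined by $h|_U$, and adding a continuous function $f$ to $h$ multiplies the length element by $e^{\xi f}$. For fixed $z$ and $r$, the field $h^{z,r}:=h(z+r\,\cdot)-h_r(z)$ has the law of $h$, and a.s.
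\[
D_{h^{z,r}}=\fs_r(z)^{-1}D_h(z+r\,\cdot,z+r\,\cdot).
\]
See~\cite{DFGPS,GM} for these properties. For an annulus $\BB A$, let $\acr(\BB A)$ be the $D_h$-distance between its boundary circles. Let $\aro(\BB A)$ be the infimum of the $D_h$-lengths of loops in $\BB A$ which separate these circles. We will use three further results.
\begin{enumerate}[(L1)]
\item For a fixed annulus $\BB A$, the probability that $\acr(\BB A)<A^{-1}$ or $\aro(\BB A)>A$ decays faster than every power of $A$~\cite[Proposition 3.1]{DFGPS}.
\item If $C_0>1/(\xi(Q-2))$, then a.s.\ $|z-w|\ge D_h(z,w)^{C_0}$ for all sufficiently close $z,w$ in any given compact set~\cite[Theorem 1.7]{DFGPS}.
\item The function $\gamma\mapsto d_\gamma$ is continuous~\cite{DG}. The law of $D_h^\gamma$ is continuous in $\gamma\in(0,2)$ for the local uniform topology~\cite{Kav}.
\end{enumerate}
The facts which we need about the Brownian sphere are stated in Section~\ref{sec-facts}.

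\subsection{Main results}

\begin{thm}[First-order term of the dimension]\label{thm-main}
The function $\gamma\mapsto d_\gamma$ is differentiable at $\gamma_0$, with derivative $5/\sqrt6$. Equivalently, as $\gamma\to\gamma_0$,
\[
d_\gamma=2+\frac{\gamma^2}2+\frac\gamma{\sqrt6}+o(\gamma-\gamma_0)=4+\frac{\mathbf c}3+o(\mathbf c).
\]
\end{thm}

For the LFPP distance exponent $\lambda=1-\xi Q$, viewed as a function of $\xi$, the theorem reads $\lambda'(1/\sqrt6)=1/\sqrt6$. Expanding~\eqref{eq-guesses} gives $d_\gamma^{\rm Wat}=4+\frac{12}{35}\mathbf c+O(\mathbf c^2)$, so we obtain the following.

\begin{cor}\label{cor-wat}
There is $\delta>0$ such that $d_\gamma>d_\gamma^{\rm Wat}$ for $\gamma\in(\gamma_0-\delta,\gamma_0)$ and $d_\gamma<d_\gamma^{\rm Wat}$ for $\gamma\in(\gamma_0,\gamma_0+\delta)$.
\end{cor}

Geodesics will always have unit speed. The \emph{length measure} of a geodesic is the image of Lebesgue measure on its time interval.

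\begin{thm}[Length measure on geodesics]\label{thm-length}
Let $\gamma=\gamma_0$. Almost surely, for every $D_h$-geodesic, with length measure $\nu$, and for $\nu$-a.e.\ $z$,
\[
\lim_{r\to0}\frac{\log\nu(B_r(z))}{\log r}=1
\qquad\text{and}\qquad
\lim_{r\to0}\frac{h_r(z)}{\log r^{-1}}=-\frac1{\sqrt6}.
\]
\end{thm}

The geodesics themselves have Euclidean dimension strictly greater than one~\cite{FG}. Theorem~\ref{thm-length} therefore resembles Makarov's theorem~\cite{Mak}, according to which harmonic measure on a Jordan curve has dimension one, however rough the curve is.

Here is the idea of the proof. Cut a Brownian sphere along a geodesic, slide one side along the other, and glue the sides back together. Locally, this \emph{twist} changes the law of the surface only by a density. Now insert a flat strip between the two sides. The twist and the width of the strip are the real and imaginary parts of a complex parameter, and the uniformizing map $F$ of the glued surface depends holomorphically on this parameter. So $\log|F'|$, evaluated in the strip, is harmonic in it. Its average over twists is then the same for a thin strip as for a wide one, where it is bounded. This suggests that a typical piece of the geodesic of length $\ep$ has Euclidean diameter $\ep^{1+o(1)}$. Theorem~\ref{thm-main} follows by using a geodesic for one value of $\gamma$ as a trial path for a nearby value.

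Holomorphic dependence on twisting and grafting is familiar from McMullen's complex earthquakes~\cite{McM}. The local independence of the two sides of a geodesic was found by Dieuleveut~\cite{Die} for quadrangulations and by Mourichoux~\cite{Mou} for the Brownian sphere. We will obtain the form of twist invariance which we need directly from the Cameron--Martin theorem. The comparison of two parameters along one geodesic is due to Gwynne and Pfeffer~\cite{GP}.

\begin{remark}
We do not determine $d_\gamma$ at any $\gamma\ne\gamma_0$, and we do not claim that $d_\gamma=d_\gamma^{\rm Quad}$ beyond first order. The number $\delta$ in Corollary~\ref{cor-wat} is not explicit.
\end{remark}

\subsection{Outline}

Section~\ref{sec-makarov} is deterministic. It proves a Makarov theorem for twisted weldings, under regularity assumptions on the curves. Section~\ref{sec-tame} checks these assumptions for LQG geodesics, for every $\gamma$. Section~\ref{sec-twist} constructs the twist of the Brownian sphere and applies the two preceding sections. Section~\ref{sec-perturb} turns the resulting convergence in probability into an exponential estimate valid for $\gamma$ near $\gamma_0$, and deduces the main theorems.

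\subsection{Basic notation}

We write $\BB H_\pm$ for the upper and lower half-planes, $\BB A_{r,R}(z)=B_R(z)\setminus\ol{B_r(z)}$, and $|I|$ for the length of an interval $I$. When a curve $\eta$ is understood, we set $\|I\|=\diam\eta(I)$, where $\diam$ is Euclidean diameter and $I$ is intersected with the domain of $\eta$. The symbols $\preceq$ and $\asymp$ denote bounds up to constants. The letter $\omega$ denotes a finite positive function on $(0,\infty)$ with $\omega(0+)=0$. Like the constants $c$ and $C$, it may change from line to line.

For a conformal map $f$ on $\BB H_+$, put $\kr_f(w)=|f'(w)|\im w$. For a real interval $J$, let $w_J$ be the point at height $|J|$ above its midpoint. We use the following distortion estimates~\cite[Chapters 1 and 4]{Pom}.
\begin{enumerate}[(K1)]
\item If $w,w'$ are within hyperbolic distance $L\ge1$, then $\kr_f(w')$ and $|f(w')-f(w)|$ are at most $e^{CL}\kr_f(w)$. Also $f(B_{\im w/4}(w))\supset B_{c\kr_f(w)}(f(w))$.
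\item If $f$ is continuous up to the boundary and $|J|\asymp\dist(w,J)\asymp\im w$, then
\[
\dist(f(w),f(J))\preceq\kr_f(w)\preceq\diam f(J).
\]
\end{enumerate}
They also hold near the center of a half-disk on which $f$ is defined.

\section{A Makarov theorem for twisted weldings}\label{sec-makarov}

In this section we show that a generic twist of a welding produces a curve whose parametrization has dimension one. We first specify the regularity which we assume.

\begin{defn}[Tame curve]
A continuous injective map $\eta$ from a compact interval to $\BB C$ is \emph{almost doubling} if it satisfies (T1) below, and \emph{tame} if it satisfies all three conditions.
\begin{enumerate}[(T1)]
\item For each $\zeta>0$ there is $\theta>0$ such that, for small $\ep$, all intervals $I\subset I'$ with $|I|\ge\ep$ and $|I'|\le\ep^{-\theta}|I|$ satisfy $\|I'\|\le\ep^{-\zeta}\|I\|$.
\item For each $\zeta\in(0,1)$ there is $c>0$ such that, for small $s$, we have $\|[t-s,t+s]\|\le s^c|\eta(t)-\eta(u)|$ whenever $|t-u|\ge s^{1-\zeta}$.
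\item For each $\zeta\in(0,1)$ there is $c>0$ such that, for small $\ep$, all $R\in[\ep,1]$ and all $z$ on $\eta$, the set $\{w\in B_R(z):\dist(w,\eta)\le\ep^\zeta R\}$ has area at most $\ep^cR^2$.
\end{enumerate}
\end{defn}

Condition (T1) will also be applied to increasing real functions. By iterating it, we get $\|I'\|\le\ep^{-\omega(\theta)}\|I\|$ for any fixed $\theta>0$. In particular, $\|I\|\ge|I|^C$ for short intervals $I$.

\begin{defn}[Welding]
A \emph{$\pm$-chart} at $a\in\BB R$ is a continuous injective map on the closure of a half-disk $\BB H_\pm\cap B_\rho(a)$ which is conformal in the half-disk. Let $\phi_+,\phi_-$ be continuous increasing functions. A curve $\eta$, defined on a neighborhood of $0$, \emph{welds $(\phi_+,\phi_-)$ at} $x=(x_+,x_-)$ if there are $\pm$-charts $f_\pm$ at $\phi_\pm(x_\pm)$ which map the open half-disks to disjoint sets and satisfy
\[
f_\pm(\phi_\pm(x_\pm+t))=\eta(t)\quad\text{for all small }|t|.
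\]
\end{defn}

\begin{thm}\label{thm-makarov}
Let $\phi_\pm$ be increasing almost doubling functions on intervals $\mcl I_\pm$, and let $\mcl X\subset\mcl I_+\times\mcl I_-$ be measurable. Suppose that $\{\eta^x\}_{x\in\mcl X}$ is a measurable family of curves such that $\eta^x$ is tame near $0$ and welds $(\phi_+,\phi_-)$ at $x$. Then
\[
\frac{\log\diam\eta^x([-2^{-n},2^{-n}])}{\log2^{-n}}\longrightarrow1\quad\text{in Lebesgue measure on }\mcl X.
\]
\end{thm}

No uniqueness of the weldings is assumed. The statement is local, so after affine changes of variables we may assume that $\phi_\pm$ map $[0,1/2]$ onto itself. We extend them to odd functions with $\phi_\pm(t+1)=\phi_\pm(t)+1$. These extensions are obtained by reflection, so they are almost doubling on every compact interval. For the rest of the section,
\[
\ep=2^{-n},\qquad\ell=\log\ep^{-1},
\]
and limits are taken as $n\to\infty$.

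\subsection{Inserting a strip}

We begin by extending $\phi=\phi_+$ to a homeomorphism $\Phi_+$ of $\ol{\BB H_+}$. For dyadic $s\le1$ and $t\in s\BB Z$, put
\[
\Phi_+(t+is)=\phi(t)+i\big(\phi(t+s)-\phi(t-s)\big).
\]
Cut the box $[t,t+s]\times[s/2,s]$ into three triangles by joining the midpoint of its bottom side to its top corners, and extend $\Phi_+$ affinely to each triangle. For $\im z\ge1$ put $\Phi_+(z)=z+i$. Suppose that the six increments of $\phi$ over the dyadic intervals of length $s/2$ in $[t-s,t+2s]$ lie in $[\mu,\rho\mu]$. The three image triangles are then positively oriented, with diameter $O(\rho\mu)$ and area at least $c\mu^2$. Hence $\Phi_+$ has dilatation $O(\rho^2)$ on the box. The image of the box is within hyperbolic distance $O(\log2\rho)$ of $w_{\phi([t,t+s])}$. By (T1) we can take $\rho=s^{-o(1)}$ as $s\to0$. Define $\Phi_-$ on $\ol{\BB H_-}$ symmetrically.

Let $\phi_\pm^n$ be the piecewise linear interpolations of $\phi_\pm$ on $\ep^2\BB Z$, and let $\Phi^n_\pm$ be their extensions. Then $\Phi_\pm^n$ is $\ep^{-o(1)}$-quasiconformal, and it agrees with $\Phi_\pm$ where $|\im z|\ge\ep^2$.

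For $a\in\BB H_-$ and $b\in\BB H_+$, let $S=\{-\im b<\im z<-\im a\}$. Let $F_{a,b}$ be the quasiconformal homeomorphism of $\BB C$ which fixes $0$ and $1$, is conformal on $S$, and has the Beltrami coefficient of $\Phi_+^n(z+a)$ above $S$ and that of $\Phi_-^n(z+b)$ below $S$. This coefficient is $1$-periodic, so $F_{a,b}(z+1)=F_{a,b}(z)+1$. For $y>0$ and $x\in(\BB R/\BB Z)^2$, define
\[
X_y(x)=\log|F'(0)|,\qquad\text{where }F=F_{x_+-iy,\;x_-+iy}.
\]
Above the strip we have $F(z)=G(\Phi_+^n(z+x_+-iy))$ for a conformal map $G$ on $\BB H_+$. Since $G(w+1)=G(w)+1$, (K1) shows that
\begin{equation}\label{eq-G}
\kr_G(w)\asymp1\quad\text{when }\im w=1.
\end{equation}
Let $P_u$ denote convolution on $(\BB R/\BB Z)^2$ with the product of two Poisson kernels at height $u$.

\begin{lem}\label{lem-harmonic}
We have $X_{y+u}=P_uX_y$ for $y,u>0$. Moreover, $|X_1|$ is bounded by a universal constant.
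\end{lem}

\begin{proof}
Fix $(a_0,b_0)$, with strip $S_0$. Choose smooth functions $\chi_\pm$ of $\im z$ which vanish near the real axis, with $(\chi_+,\chi_-)=(1,0)$ above $S_0$ and $(0,1)$ below it. For $(a,b)$ near $(a_0,b_0)$, the map
\[
T(z)=z+(a_0-a)\chi_++(b_0-b)\chi_-
\]
is a diffeomorphism taking $S_0$ to $S$. The Beltrami coefficient of $F_{a,b}\circ T$ is independent of $(a,b)$ outside $S_0$, and equals $\bar\partial T/\partial T$ in $S_0$. It is therefore holomorphic in $(a,b)$. By the Ahlfors--Bers theorem~\cite{AB}, so is $F_{a,b}(T(z))$ for each $z$. As $T$ is the identity near $0$, the function $\log|F_{a,b}'(0)|$ is harmonic in each of $a$ and $b$.

This function is $1$-periodic in each variable. By Koebe's theorem in $S$ and the normalization $F_{a,b}(1)-F_{a,b}(0)=1$, it is universally bounded when $|\im a|,|\im b|\ge1$. Hence its Fourier coefficient of index $(k,k')$ is a multiple of $e^{-2\pi(|k\im a|+|k'\im b|)}$, which gives the claim.
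\end{proof}

Two more statements are needed for Theorem~\ref{thm-makarov}. The first holds for all twists, including those at which no welding is given.

\begin{lem}\label{lem-apriori}
Uniformly in $x$ and $y\in[\ep,1]$, we have $|X_y(x)|\preceq\ell$. For each $\zeta>0$ and all large $n$, we also have $|F'(t)|\le\ep^{-\omega(\zeta)}|F'(0)|$ whenever $t$ is real and $|t|\le\ep^{-\zeta}y\le1$.
\end{lem}

\begin{prop}\label{prop-compare}
Suppose that a tame curve welds $(\phi_+,\phi_-)$ at $x$. Fix $\theta\in(0,1]$ and let $y=\ep^\theta$. Then
\[
X_y(x)=\log\frac{\|[-y,y]\|}y+o(\ell).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm-makarov}, assuming Lemma~\ref{lem-apriori} and Proposition~\ref{prop-compare}]
Fix $\kappa>0$ and $N\in\BB N$. Put $y_j=\ep^{j/N}$ and $\Delta_j=(X_{y_j}-X_{y_{j-1}})/\ell$ for $1\le j\le N$. By Lemma~\ref{lem-apriori}, these functions are uniformly bounded.
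\medskip

\noindent\textit{Step 1: the sum of squares is small.} Let $x\in\mcl X$. Proposition~\ref{prop-compare} gives $\Delta_j(x)=1/N-\delta_j+o(1)$, where
\[
\delta_j=\frac1\ell\log\frac{\|[-y_{j-1},y_{j-1}]\|}{\|[-y_j,y_j]\|}\ge0.
\]
By (T1), for large $n$ we have $\delta_j\le\omega(1/N)$ and $\sum_j\delta_j\le C$, with $\omega$ and $C$ depending only on $x$. Thus $\limsup_n\sum_j\Delta_j(x)^2\to0$ as $N\to\infty$. Let $\mcl X_N\subset\mcl X$ be the set on which this upper limit is at most $\kappa$. The measure of $\mcl X\setminus\mcl X_N$ tends to zero as $N\to\infty$.
\medskip

\noindent\textit{Step 2: almost orthogonality.} Let $j\ge i+2$ and $\psi=1_{\mcl X_N}\Delta_i$. By Lemma~\ref{lem-harmonic} and the symmetry of the Poisson kernel,
\[
\int\psi\Delta_j=\int\frac{X_\ep}\ell\,(P_{y_j-\ep}-P_{y_{j-1}-\ep})\psi.
\]
The same lemma gives $|\nabla\Delta_i|\preceq1/y_i$. We have $y_{j-1}/y_i\to0$, and translation acts continuously on $1_{\mcl X_N}$ in $L^1$. So $P_u\psi-\psi\to0$ in $L^1$, uniformly for $u\le y_{j-1}$. Since $X_\ep/\ell$ is bounded, the integral above tends to zero. Consequently
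\[
\limsup_n\int_{\mcl X_N}\Big(\sum_j\Delta_j\Big)^2\le3\limsup_n\int_{\mcl X_N}\sum_j\Delta_j^2\le3\kappa.
\]
Now $\sum_j\Delta_j=X_\ep/\ell+o(1)$. Sending $N\to\infty$ and then $\kappa\to0$ shows that $X_\ep/\ell\to0$ in measure on $\mcl X$. We conclude by Proposition~\ref{prop-compare} with $\theta=1$.
\end{proof}

\subsection{A bound which holds for every twist}

\begin{proof}[Proof of Lemma~\ref{lem-apriori}]
For real $t$, let $I=x_++[t,t+y]$ and $J=\phi_+^n(I)$. We claim that, uniformly in $x$, $y$ and $t$,
\begin{equation}\label{eq-link}
\Lambda:=\big|\log(y|F'(t)|)-\log\kr_G(w_J)\big|=o(\ell).
\end{equation}
This implies the lemma. Indeed, $\ep^C\le|J|\le1$, so $|\log\kr_G(w_J)|\preceq\ell$ by~\eqref{eq-G} and (K1). If $|t|\le\ep^{-\zeta}y$, then by (T1) the points $w_J$ corresponding to $t$ and to $0$ are within hyperbolic distance $\omega(\zeta)\ell$, and we apply (K1) again.

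To prove~\eqref{eq-link}, let $\nu$ be the image under $\phi_+^n$ of the uniform probability measure on $I$, and put
\[
\mcl E=\iint\log\frac{|J|}{|w-w'|}\,d\nu(w)\,d\nu(w').
\]
Fix $\theta\in(0,1/2)$. At the images of $s,s'\in I$ with $|s-s'|\ge\ep^\theta y$, the integrand is at most $\omega(\theta)\ell$ by (T1). For all $s,s'$, it is at most $C\ell+\log(y/|s-s'|)$, because the slope of $\phi_+^n$ lies between $\ep^C$ and $\ep^{-2}$. Hence $\mcl E=o(\ell)$.

Let $B=B_{y/2}(t)$ and $B'=B_{|J|/2}(w_J)$. By Koebe's theorem, $F(B)$ and $G(B')$ have diameters comparable to $y|F'(t)|$ and $\kr_G(w_J)$. Since $F(S)$ and $G(\BB H_+)$ are disjoint, the distance between these two sets is at least a constant times the larger diameter. If $\Lambda$ is large, a truncated logarithm therefore gives a Lipschitz function $v$ which equals $0$ on $F(B)$, equals $1$ on $G(B')$, and has $\int|\nabla v|^2\preceq1/\Lambda$.

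Let $\bar v=\int v\circ G\,d\nu$. This is also the average of $v\circ F$ over $[t,t+y]+iy$. The trace inequality in $S$ and the conformal invariance of Dirichlet energy give $\bar v^2\preceq1/\Lambda$. Next, reflect $v\circ G$ evenly across $\BB R$ and integrate it against the difference of $\nu$ and the uniform probability measure on $B'$. This signed measure has total mass zero and logarithmic energy $\mcl E+O(1)$. The Cauchy--Schwarz inequality gives $(1-\bar v)^2\preceq(1+\mcl E)/\Lambda$. Therefore $\Lambda\preceq1+\mcl E=o(\ell)$.
\end{proof}

\subsection{The strip has a negligible effect on larger scales}

\begin{proof}[Proof of Proposition~\ref{prop-compare}]
Call the curve $\eta$, and assume that $\eta(0)=0$. Fix $\zeta\in(0,\theta)$ and set
\[
y'=\ep^{-\zeta}y,\qquad r=\max_{|t|\le y'}|\eta(t)|.
\]
Define $H(z)=f_\pm(\Phi_\pm(x_\pm+z))$ for $z\in\ol{\BB H_\pm}$. This map is continuous and injective on a small fixed disk $U\subset B_{1/4}(0)$ centered at $0$. So it is a homeomorphism onto a neighborhood of some $\ol{B_{r_0}(0)}$, and $H(t)=\eta(t)$ for real $t$.

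Let $\Psi$ be the map which doubles the imaginary part on $\{|\im z|\le y\}$ and translates by $\pm iy$ on the two complementary half-planes. Put $g=F\circ\Psi\circ H^{-1}$. Then $g(\eta(t))=F(t)$. Since $\Phi^n_\pm=\Phi_\pm$ at heights at least $y$, the map $g$ is conformal off $H(U_y)$, where $U_y=U\cap\{|\im z|\le y\}$. On the upper side it equals $G\circ f_+^{-1}$.
\medskip

\noindent\textit{Step 1: the energy near the curve.} We claim that for some $c>0$ and all large $n$,
\begin{equation}\label{eq-energy}
\int_{U_y}\frac{|\nabla H|^2}{(|H|\vee r)^2}\le\ep^c.
\end{equation}
Let $s\le2y$ be dyadic, and consider the layer $U\cap\{s/2\le|\im z|\le s\}$. If $z$ is in this layer and has real part $t$, then the construction of $\Phi_\pm$, (K1) and (K2) give
\[
|H(z)-\eta(t)|\le s^{-o(1)}\|[t-s,t+s]\|.
\]
One of the times $\pm y'$ is at distance at least $y'\ge s^{1-\zeta/2}$ from $t$. Its image is within $|\eta(t)|+r$ of $\eta(t)$. So (T2) yields $|H(z)-\eta(t)|\le s^c(|H(z)|\vee r)$.

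By (T1) we have $r\ge s^C$. We apply (T3) in the $O(\log s^{-1})$ balls $B_{2^kr}(0)$, $k\ge0$, which are needed to cover $H(U)$. It shows that the integral of $(|w|\vee r)^{-2}$ over the image of the layer is at most $s^c$, for a smaller $c$. On the layer, $|\nabla H|^2$ is at most $s^{-o(1)}$ times the Jacobian of $H$. Summing over $s$ proves~\eqref{eq-energy}.
\medskip

\noindent\textit{Step 2: moduli of annuli.} Let $\BB A=\BB A_{r_1,r_2}(0)$, where $r/100\le r_1$ and $100r_1\le r_2\le r_0$. We normalize the modulus so that $\BB A$ has modulus $M_0=\log(r_2/r_1)$. Let $M_1$ be the modulus of $g(\BB A)$.

Let $u$ be either $\log|w|$ or the circle-valued function $\arg w$. Each has Dirichlet energy $2\pi M_0$ on $\BB A$. The function $u\circ H$ is continuous and is locally Lipschitz off $\BB R$. By~\eqref{eq-energy}, it has energy $O(\ep^c)$ in $U_y\cap H^{-1}(\BB A)$. So it belongs locally to $W^{1,2}$, also across $\BB R$. Since $F\circ\Psi$ is $\ep^{-o(1)}$-quasiconformal and $g$ is conformal off $H(U_y)$,
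\[
\int_{g(\BB A)}|\nabla(u\circ g^{-1})|^2\le2\pi M_0+o(1).
\]
The left side is at least $2\pi M_0^2/M_1$ for the first choice of $u$, and at least $2\pi M_1$ for the second. Hence $M_1=M_0+o(1)$.
\medskip

\noindent\textit{Step 3: from moduli to diameters.} Let $g_{\min}(\rho)$ and $g_{\max}(\rho)$ be the extreme values of $|g|$ on $\partial B_\rho(0)$. By Teichm\"uller's theorem~\cite[Chapter III]{Ahl}, a ring domain separating $\{0,z_1\}$ from $\{z_2,\infty\}$ has modulus at most $\log(16(1+|z_2/z_1|))$. Together with the monotonicity of the modulus, this gives
\begin{equation}\label{eq-minmax}
g_{\min}(r_2)/g_{\max}(r_1)\asymp r_2/r_1.
\end{equation}
We have $g_{\min}(r_0)\le1$, since $1=F(1)$ is not in the range of $g$. We also have $g_{\max}(r_0/100)\succeq1$ by~\eqref{eq-G}, since $g(B_{r_0/100}(0))$ contains the image under $G$ of a fixed ball. So~\eqref{eq-minmax} gives first $g_{\min}(r_0)\asymp1$, then $g_{\max}(r)\asymp g_{\max}(r/100)\asymp r$, and then $g_{\min}(r)\asymp r$. By the definition of $r$,
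\[
\max_{|t|\le y'}|F(t)|\asymp r.
\]
The left side is at least $y|F'(0)|/4$ by Koebe's theorem. It is at most $\ep^{-\zeta-\omega(\zeta)}y|F'(0)|$ by Lemma~\ref{lem-apriori}. By (T1), $r$ and $\|[-y,y]\|$ differ by a factor of at most $\ep^{-\omega(\zeta)}$. We finish by sending $\zeta\to0$.
\end{proof}

\section{LQG geodesics are tame}\label{sec-tame}

In this section $\gamma\in(0,2)$ is arbitrary. A \emph{geodesic arc} is the restriction of a $D_h$-geodesic to a compact interval in the interior of its time interval. Our aim is the following statement.

\begin{prop}\label{prop-tame}
Almost surely, the following is true for every geodesic arc $\eta$.
\begin{enumerate}[A.]
\item The curve $\eta$ is tame.
\item Let $t_0$ be an interior time, let $\phi$ be continuous and increasing, and let $f$ be a chart at $\phi(t_0)$ with $f\circ\phi=\eta$ near $t_0$. Then $\phi$ is almost doubling near $t_0$.
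\end{enumerate}
\end{prop}

Given a geodesic arc, call $\BB A_{r,R}(z)$ \emph{small} if $\ol{B_R(z)}$ contains neither endpoint of the underlying geodesic. This holds whenever $\ol{B_R(z)}$ meets the arc and $R$ is below a threshold depending on the arc. A geodesic which visits the inner disk of a small annulus hits every loop around the annulus both before and after the visit. So for a small annulus,
\begin{equation}\label{eq-loop}
\eta(a),\eta(b)\in\ol{B_r(z)}\quad\Longrightarrow\quad|b-a|\le\aro(\BB A_{r,R}(z)).
\end{equation}

\subsection{Estimates which hold at every point}

\begin{lem}\label{lem-uniform}
There is a universal constant $C$ such that a.s.\ the following is true for each compact $K$ and each $\zeta>0$. For small $\ep$, all $z\in K$ and all $\ep\le r\le R\le1$,
\begin{gather}
|h_r(z)-h_R(z)|\le C\sqrt{\log\ep^{-1}\,\log(2R/r)},\label{eq-osc}\\
\acr(\BB A_{r,2r}(z))\ge\ep^\zeta\fs_r(z),\qquad\aro(\BB A_{r,2r}(z))\le\ep^{-\zeta}\fs_r(z).\label{eq-unif}
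\end{gather}
For large $n$ and all $w\in K\cap4^{-n}\BB Z^2$,
\begin{equation}\label{eq-chi}
\sum_{j=0}^n|h_{2^{-j}}(w)-h_{2^{-j-1}}(w)|^2\le Cn.
\end{equation}
\end{lem}

\begin{proof}
Call $(z,r)$ a \emph{dyadic pair} if $r\in2^{\BB Z}$ and $z\in r\BB Z^2$. The oscillation of $h_{r'}(z')$ over $|z'-z|\le r$ and $r'\in[r,2r]$ has a Gaussian tail which does not depend on the pair, by scaling and the Borell--TIS inequality. Gaussian tail bounds and a union bound over $\ep^{-O(1)}$ dyadic pairs give~\eqref{eq-osc}. The boundary circles of any $\BB A_{r,2r}(z)$ are separated by an annulus $z'+r'\BB A$, where $(z',r')$ is a dyadic pair and $\BB A$ belongs to a fixed finite list. So~\eqref{eq-unif} follows from (L1), a union bound and~\eqref{eq-osc}. The increments in~\eqref{eq-chi} are i.i.d.\ Gaussian, so Chernoff's bound applies. In each case we conclude by the Borel--Cantelli lemma.
\end{proof}

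Let $I$ be a short time interval of a geodesic arc, let $z\in\eta(I)$, and let $r=\|I\|$. Then $\eta(I)$ lies in $\ol{B_r(z)}$ and crosses $\BB A_{r/4,r/2}(z)$. By~\eqref{eq-loop}, Lemma~\ref{lem-uniform} and (L2),
\begin{equation}\label{eq-size}
\fs_{\|I\|}(z)=|I|^{1+o(1)}\quad\text{uniformly as }|I|\to0.
\end{equation}

We next state a decoupling inequality. An event is \emph{local to} a domain $V$ if it is determined by $h|_V$ viewed modulo additive constants.

\begin{lem}\label{lem-decouple}
Let $V$ be a disk or an annulus. Let $V_1,\dots,V_N$ be scaled and translated copies of $V$ which cover no point more than $m$ times. If $E_i$ is local to $V_i$, then
\[
\BB P\Big[\bigcap_iE_i\Big]\le\prod_i\BB P[E_i]^{1/(C_Vm)},
\]
where $C_V$ depends only on the shape of $V$.
\end{lem}

\begin{proof}
In the Dirichlet space modulo constants, let $\Pi_i$ be the projection onto the orthogonal complement of the functions which are constant on $V_i$. The event $E_i$ is determined by the variables $(h,g)_\nabla$ with $g$ in the range of $\Pi_i$. By Sobolev extension and scaling, the Dirichlet energy of $\Pi_if$ is at most $C_V\int_{V_i}|\nabla f|^2$. Thus $\sum_i\Pi_i\le q:=C_Vm$. By duality, $\|\sum_ig_i\|_\nabla^2\le q\sum_i\|g_i\|_\nabla^2$ whenever each $g_i$ is in the range of $\Pi_i$.

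We now use~\cite[Theorem 1]{CDP}. It says that if the covariance matrix of a centered Gaussian vector $(Y_1,\dots,Y_N)$ is at most $q$ times its block diagonal part, then $\BB E\prod_if_i(Y_i)\le\prod_i\BB E[f_i(Y_i)^q]^{1/q}$ for all $f_i\ge0$. The lemma follows by finite-dimensional approximation.
\end{proof}

\begin{lem}\label{lem-most}
For each annulus $V$ centered at $0$ and each $\delta>0$, there is $p=p(V,\delta)>0$ with the following property. Let $E$ be local to $V$, with $\BB P[E]\ge1-p$. Almost surely, for each compact $K$, all large $n$ and all $w\in K\cap4^{-n}\BB Z^2$, the field $h^{w,2^{-j}}$ satisfies $E$ for all but at most $\delta n$ values of $j\in\{1,\dots,n\}$.
\end{lem}

\begin{proof}
The annuli $w+2^{-j}V$ have bounded overlap. By Lemma~\ref{lem-decouple} and a union bound, the probability of failure is $O(16^n2^np^{c\delta n})$, with $c=c(V)$. This is summable if $p$ is small.
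\end{proof}

Call $\BB A_{r,2r}(z)$ \emph{$A$-regular} if the distance across it is greater than $A^{-1}\fs_r(z)$ and the distance around it is less than $A\fs_r(z)$. This event is local to $\BB A_{r/2,4r}(z)$, and its probability tends to $1$ as $A\to\infty$. The next lemma is a variant of the argument for~\cite[Proposition 4.3]{DFGPS}.

\begin{lem}\label{lem-count}
Let $I\subset I'$ be time intervals of a geodesic arc $\eta$. Suppose that $\eta(I')$ crosses $N$ disjoint small $A$-regular annuli. Suppose also that the closed inner disk of each of them contains $\eta(a)$ and $\eta(b)$ for some interval $[a,b]\supset I$. Then
\[
N\le(A^2+1)\big(1+2\log(|I'|/|I|)\big).
\]
\end{lem}

\begin{proof}
For each annulus, choose an open interval $J\subset I'$ during which $\eta$ crosses it while staying inside it. These intervals are disjoint. At one endpoint of $J$ the curve is on the inner circle. By~\eqref{eq-loop}, the convex hull of $I$ and this endpoint has length at most $A^2|J|$. So the integral of $(|I|+\dist(t,I))^{-1}$ over $J$ is at least $(A^2+1)^{-1}$. Its integral over $I'$ is at most $1+2\log(|I'|/|I|)$.
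\end{proof}

\subsection{Regularity of the curve}

\begin{proof}[Proof of Proposition~\ref{prop-tame}, assertion A]
\textit{Step 1: condition (T1).} Suppose that $I\subset I'$, $|I|\ge\ep$ and $\|I'\|>\ep^{-\zeta}\|I\|$. By (L2), $\|I\|\ge2^{-n}$ for some $n\asymp\log\ep^{-1}$. Let $w\in4^{-n}\BB Z^2$ be nearest to a point of $\eta(I)$. Consider the annuli $\BB A_{r,2r}(w)$ with $r$ dyadic and $2\|I\|\le r\le\|I'\|/8$. By Lemma~\ref{lem-most}, for a suitable $A=A(\zeta)$, at least $\frac\zeta2\log_2\ep^{-1}$ of them are small and $A$-regular. Lemma~\ref{lem-count} then gives $|I'|>\ep^{-\theta}|I|$ for some $\theta=\theta(\zeta)>0$.
\medskip

\noindent\textit{Step 2: condition (T2).} Let $|t-u|\ge s^{1-\zeta}$, $z=\eta(t)$ and $R=|\eta(t)-\eta(u)|\wedge1$. Then $R\ge s^C$ by (L2). Suppose that $\|[t-s,t+s]\|>s^cR$ for some $c\in(0,1)$. Lemma~\ref{lem-uniform} gives
\[
2s\ge s^{o(1)}\fs_{s^cR}(z)\ge s^{C\sqrt c+o(1)}\fs_R(z)\ge s^{C\sqrt c+o(1)}|t-u|.
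\]
The last inequality uses~\eqref{eq-loop} when $R$ is small, and is trivial when $R$ is bounded below. This is a contradiction if $C\sqrt c<\zeta$. Decreasing $c$ absorbs the truncation in the definition of $R$.
\medskip

\noindent\textit{Step 3: holes.} Call $B_r(z)$ a \emph{hole} if $\aro(\BB A_{2r,3r}(z))<\acr(\BB A_{r,2r}(z))$. A geodesic with endpoints outside $B_{3r}(z)$ cannot enter a hole. The event that $B_r(z)$ is a hole is local to $B_{4r}(z)$. It has positive probability, as one sees by adding to $h$ a large bump function supported in $\BB A_{r,2r}(z)$.

Let $E$ be the event that every disk of radius $1/20$ in $\BB A_{1/10,2}(0)$ contains $B_{4r}(z)$ for some hole $B_r(z)$ with $r=2^{2-m}$ and $z\in r\BB Z^2$. By Lemma~\ref{lem-decouple} for disjoint disks, $\BB P[E]\to1$ as $m\to\infty$.

Call a dyadic square of side $2^{-j}$ \emph{porous} if it contains a dyadic square of side $2^{-j-m}$ at distance more than $2^{-j-m}$ from $\eta$. Given $\delta>0$, we apply Lemma~\ref{lem-most} to $E$ with $m$ large. For large $n$, every point in a given bounded set then lies in a porous square for all but $\delta n$ of the generations $j\le n$. Here the endpoints of the underlying geodesic cause no difficulty, since a tiny hole close to one of them is far from $\eta$.
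\medskip

\noindent\textit{Step 4: condition (T3).} We use the standard argument for mean porous sets; compare~\cite{KR}. Let $j_0+3\delta n\le j_1\le n$, and let $z$ be uniform in a dyadic square of side $2^{-j_0}$ near $\eta$. Reveal the dyadic squares containing $z$ along one residue class of generations modulo $m$. At each porous generation in $[j_0,j_1-m]$, the next step shows that $\dist(z,\eta)>2^{-j_1}$ with conditional probability at least $4^{-m}$. For every $z$, some residue class contains at least $\delta n/m$ such generations. Hence $\dist(z,\eta)\le2^{-j_1}$ has probability at most $m(1-4^{-m})^{\delta n/m}$. Taking $2^{-n}\asymp\ep^2$, $2^{-j_0}\asymp R$, $2^{-j_1}\in[\ep^\zeta R,2\ep^\zeta R)$ and $\delta=\zeta/7$ gives (T3).
\end{proof}

\subsection{Regularity of the boundary correspondence}

For assertion B we need annuli along a hyperbolic geodesic in one side of $\eta$. These are not concentric, so we use the following selection lemma. The count in its proof is in the spirit of~\cite{CK}.

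\begin{lem}\label{lem-select}
Fix $L\ge1$. From any set of $M$ dyadic pairs we can select at least $c_LM$ pairs $(z,r)$, and for each of them a radius $\rho\in\{Lr,32Lr\}$, so that the annuli $\BB A_{\rho/2,4\rho}(z)$ are disjoint.
\end{lem}

\begin{proof}
Examine the pairs in order of increasing $r$. Select a pair if one of its two annuli avoids all those already chosen. Let $N$ be the number of selected pairs and $\mcl P$ the set of their centers. We show that $O(N)$ pairs are rejected.

There are $O(N)$ pairs $(z,r)$ which are obstructed by a selected pair $(z',r')$ with $r'\ge r/1000$. For every other rejected pair, both annuli meet much smaller chosen annuli. So $\mcl P$ contains two points of $B_{129Lr}(z)$ at distance at least $11Lr$ from each other. Choose maximal $s$-separated subsets $\mcl P_s\subset\mcl P$, for $s\in2^{\BB Z}$, which increase as $s$ decreases. Then $\mcl P_r$ has two distinct points in $B_{130Lr}(z)$. They cannot both lie in $\mcl P_s$ when $s>260Lr$. So one of them first appears at a scale $s\in[r,260Lr]$. Each point of $\mcl P$ plays this role for only $O(1)$ dyadic pairs.
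\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-tame}, assertion B]
We treat a $+$-chart, and work in a sufficiently small neighborhood of $t_0$. Let $I\subset I'$ with $|I|\ge\ep$. Put $J=\phi(I)$, and suppose that $|\phi(I')|>\ep^{-\zeta}|J|$. Let $M=\lfloor\zeta\log_2\ep^{-1}\rfloor-3$, and let $x$ be the midpoint of $J$. For $1\le k\le M$, set
\[
w_k=x+i2^k|J|,\qquad z_k=f(w_k),\qquad r_k=\kr_f(w_k).
\]

\noindent\textit{Step 1: geometry of the chain.} By (K1), $r_{k+1}\asymp r_k$ and $|z_{k+1}-z_k|\preceq r_k$, and the balls $B_{cr_k}(z_k)$ are disjoint. By (K2), $B_{Cr_k}(z_k)$ meets the images of both intervals $x\pm[2^k|J|,2^{k+1}|J|]$. One of these intervals lies in $\phi(I')$. Therefore $B_{Cr_k}(z_k)$ meets $\eta(I')$ and contains $\eta(a),\eta(b)$ for some $[a,b]\supset I$. In particular, $r_k\ge\ep^C$ by (L2). We also have $r_k\preceq\|I'\|$ by (K2). Since the balls $B_{cr_k}(z_k)$ are disjoint, for each fixed $c'>0$ only $O(1)$ indices satisfy $r_k>c'\|I'\|$.
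\medskip

\noindent\textit{Step 2: a union bound over chains.} Round each $(z_k,r_k)$ to a dyadic pair $(z,r)$ with $r\asymp r_k$ and $|z-z_k|\le r$. Choose a universal $L$ so that $B_{Lr}(z)\supset B_{Cr_k}(z_k)$. The rounded sequence contains at least $cM$ distinct pairs. For arcs in a given compact set, it belongs to a deterministic family of at most $\ep^{-C}C^M$ such sequences.

For each sequence in this family, use Lemma~\ref{lem-select} to fix at least $cM$ disjoint annuli $\BB A_{\rho/2,4\rho}(z)$. Let $p_A$ be the probability that an annulus is not $A$-regular. By Lemma~\ref{lem-decouple}, the probability that half or more of the annuli $\BB A_{\rho,2\rho}(z)$ are not $A$-regular is at most $2^Mp_A^{cM}$. If $A=A(\zeta)$ is large, the Borel--Cantelli lemma shows that for small dyadic $\ep$ this happens for no sequence in the family.

By Step 1, all but $O(1)$ of the regular annuli attached to our chain satisfy the hypotheses of Lemma~\ref{lem-count}. That lemma gives $|I'|>\ep^{-\theta}|I|$ for some $\theta=\theta(\zeta)>0$, which is (T1) for $\phi$.
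\end{proof}

\section{Twisting the Brownian sphere along a geodesic}\label{sec-twist}

Throughout this section $\gamma=\gamma_0$. For a curve and a time interval $J$, write
\[
\tau(J)=-\log_2\|J\|.
\]
A time $t$ of a geodesic is \emph{$(m,\kappa)$-exceptional} if it lies in a closed time interval $J$ with $2^{-m}/m\le|J|\le m2^{-m}$ and $|\tau(J)-m|\ge\kappa m$. Let $\Theta_{m,\kappa}(D,K)$ be the supremum, over the $D$-geodesics contained in $K$, of the Lebesgue measure of the set of such times. We will prove the following.

\begin{prop}\label{prop-brownian}
For each compact $K$ and each $\kappa>0$, we have $\Theta_{m,\kappa}(D_h,K)\to0$ in probability as $m\to\infty$.
\end{prop}

\subsection{Facts about the Brownian sphere}\label{sec-facts}

Let $\be$ be a normalized Brownian excursion on $[0,1]$, and let $\be(u,v)$ be its minimum between $u$ and $v$. Write $u\sim v$ if $\be(u)=\be(v)=\be(u,v)$. Given $\be$, let $Z$ be the continuous centered Gaussian process with covariance $\be(u,v)$. For $u\le v$, put
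\[
D^\circ(u,v)=D^\circ(v,u)=Z_u+Z_v-2\max\Big(\min_{[u,v]}Z,\ \min_{[0,u]\cup[v,1]}Z\Big).
\]
Let $D(u,v)$ be the infimum of $\sum_iD^\circ(u_i,v_i)$ over finite chains with $u\sim u_1$, $v_i\sim u_{i+1}$ and $v_k\sim v$. The Brownian sphere is the quotient $\mcl S=[0,1]/\{D=0\}$. We write $\bp$ for the projection and $\mu$ for the image of Lebesgue measure. For $0\le t\le-\min Z$, let $u_+(t)$ and $u_-(t)$ be the first and last times at which $Z=-t$. The following statements hold a.s.
\begin{enumerate}[(S1)]
\item We have $\bp(u)=\bp(v)$ if and only if $u\sim v$ or $D^\circ(u,v)=0$. No $u\in(0,1)$ has a nontrivial class for both relations~\cite{LG07,LP}.
\item The path $\Gamma(t)=\bp(u_+(t))=\bp(u_-(t))$ is the unique geodesic between its endpoints. These are distributed as two independent samples from $\mu$~\cite{LG10}.
\item Fix distinct $z_1,z_2\in\BB C$, and mark the images of three independent uniform times. The marked space determines, up to reflection, a homeomorphism of $\mcl S$ onto the Riemann sphere which sends the marked points to $z_1,z_2,\infty$. It turns $D$ into a constant multiple of the $\gamma_0$-LQG metric of a quantum sphere field $\mathsf h$~\cite{MS,GM}. On each bounded domain whose closure avoids $z_1$ and $z_2$, the laws of $\mathsf h$ and $h$ modulo additive constants are mutually absolutely continuous~\cite{AHS}.
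\item Consider simple random walk on the $D$-Voronoi cells of a Poisson process of intensity $\beta\mu$. As $\beta\to\infty$, its conditional law given $\mcl S$, modulo time parametrization, converges in probability to the law of Brownian motion in the embedding of (S3). The convergence is uniform in the starting point~\cite[Theorem 1.1]{GMS}.
\item Let $\eta$ be any geodesic, let $s<t$ be interior times, and let $\kappa>0$. Every geodesic $\sigma$ whose endpoints are close enough to $\eta(s)$ and $\eta(t)$ contains $\eta([s+\kappa,t-\kappa])$. Apart from its initial and final segments of length $\kappa$, it is contained in $\eta$~\cite[Theorem 1.7]{MQ}.
\end{enumerate}
We identify $\mcl S$ with the Riemann sphere by (S3). A path in a compact subset $K$ of a domain $U$, of length less than the distance from $K$ to $\partial U$, is a geodesic if and only if it is a geodesic for the internal metric of $U$. So by (S3), Proposition~\ref{prop-tame} holds for sufficiently short geodesic arcs of $\mcl S$ away from the marked points.

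\begin{lem}\label{lem-rigid}
There is a set of realizations of full probability with the following property. Let $\iota$ be a homeomorphism between connected open subsets of two spheres from this set. If $\iota$ preserves measure and is a local isometry, then it is conformal or anticonformal.
\end{lem}

\begin{proof}
Choose a deterministic sequence of values of $\beta$ along which (S4) holds a.s., and keep the realizations for which it does. Couple the Poisson processes on the two spheres so that they correspond under $\iota$. The largest cell diameter tends to zero in probability. So with probability tending to $1$, the map $\iota$ matches the cells, and their adjacencies, near any given compact subset of its domain. In the limit, $\iota$ maps Brownian motion, run until it leaves a small disk, to a time-changed Brownian motion. In local coordinates $\iota$ and $\iota^2$ therefore have the mean value property, and are harmonic. This gives $\partial\iota\,\bar\partial\iota=0$. One factor is holomorphic and the other is antiholomorphic, so one of them vanishes identically.
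\end{proof}

\subsection{The twist is a Cameron--Martin shift}

\begin{lem}\label{lem-typical}
For Lebesgue-a.e.\ $b>0$, we have $-\frac1n\log_2\diam\Gamma([b-2^{-n},b+2^{-n}])\to1$ in probability on the event $\{b<-\min Z\}$.
\end{lem}

\begin{proof}
The functions $u_\pm$ are monotone. So for a.e.\ $b$ they are a.s.\ continuous at $b$ on the event in question. Fix such a $b$. By (S1) and this continuity, $\bp^{-1}(\Gamma(b))=\{u_+(b),u_-(b)\}$, and both of these times have trivial $\sim$-classes.
\medskip

\noindent\textit{Step 1: shifting the labels.} Take rational times $v_+,v_-$ and rationals $0<a_1<a_2$. Let $\psi$ be the continuous function which is $0$ on $[0,a_1]$, is $1$ on $[a_2,\infty)$, and is linear in between. Put $k_\pm(u)=\psi(\be(u,v_\pm))$. These functions are constant on $\sim$-classes. They lie in the Cameron--Martin space of $Z$ given $\be$: indeed, $k_\pm(u)$ is the covariance of $Z_u$ with the integral of $\psi'$ against the labels along the ancestral line of $v_\pm$.

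Let $E$ be the event that $b<-\min Z$, that $(k_+,k_-)=(1,0)$ near $u_+(b)$, and that $(k_+,k_-)=(0,1)$ near $u_-(b)$. Since the $\sim$-classes of $u_\pm(b)$ are trivial, both values $\be(u_\pm(b))$ exceed $\be(u_+(b),u_-(b))$. So the countably many events $E$ cover $\{b<-\min Z\}$ up to a null set, and it suffices to work on one of them.

For $x\in\BB R^2$, let $Z^x=Z+x_+k_++x_-k_-$. We use a superscript $x$ for objects built from $(\be,Z^x)$, with the same three marked times. By absolute continuity and Fubini's theorem, it is a.s.\ the case that for a.e.\ $x$, the sphere $\mcl S^x$ has all of the almost sure properties listed above.

On $E$, choose $\delta\in(0,b)$ so small that $b+2\delta<-\min Z$ and that $k_+,k_-$ are constant on each of
\[
I_+=[u_+(b-\delta),u_+(b+\delta)],\qquad I_-=[u_-(b+\delta),u_-(b-\delta)].
\]
Let $|x_+|+|x_-|<\delta/4$. Then $Z^x=Z+x_\pm$ on $I_\pm$, and the minima of $Z$ and $Z^x$ are attained between $I_+$ and $I_-$. Consequently the shift does not change $D^\circ$ on $I_+\times I_+$ or on $I_-\times I_-$. Moreover $u^x_\pm(t)=u_\pm(t+x_\pm)$ for $|t-b|<\delta/2$. By (S1), the rule $\iota_\pm(\bp(u))=\bp^x(u)$ defines homeomorphisms $\iota_\pm:\bp(I_\pm)\to\bp^x(I_\pm)$, and
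\begin{equation}\label{eq-twist}
\iota_\pm(\Gamma(t+x_\pm))=\Gamma^x(t)\quad\text{for }|t-b|<\delta/2.
\end{equation}

\noindent\textit{Step 2: each side is moved isometrically.} By compactness, there is an open ball $B$ centered at $\Gamma(b)$ such that $\bp^{-1}(B)$ lies in the interior of $I_+\cup I_-$. Put $O_\pm=(B\setminus\Gamma)\cap\bp(I_\pm)$.

Let $u\in I_+$ with $\bp(u)\in O_+$. The $\sim$-class of $u$ is in the interior of $I_+$, since $k_+$ is constant on it. As $\bp(u)\notin\Gamma$, we have $Z_u>\min_{[0,u]}Z$. So $Z$ takes values smaller than $Z_u$ in $I_+$ on both sides of $u$. Hence the $D^\circ$-class of $u$ is also in the interior of $I_+$, and it is the same for $Z$ and $Z^x$. In other words, $\bp(u)$ and $\bp^x(u)$ have the same preimage, which lies in the interior of $I_+$. The same reasoning applies to $I_-$.

It follows that $O_+$ and $O_-$ are disjoint open sets which partition $B\setminus\Gamma$, that $\iota_+(O_+)$ and $\iota_-(O_-)$ are disjoint open sets, and that $\iota_\pm$ preserves measure on $O_\pm$. Near a point of $O_\pm$, and near its image, every almost optimal chain in the definition of the distance uses only times in $I_\pm$. Thus $\iota_\pm$ is a local isometry on $O_\pm$.
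\medskip

\noindent\textit{Step 3: identifying the welding.} By uniformizing the complement of $\Gamma$, we obtain charts $f_\pm$ for its two sides and increasing functions $\phi_\pm$ with $f_\pm\circ\phi_\pm=\Gamma$ near $b$. These do not depend on $x$. By Proposition~\ref{prop-tame}, the functions $\phi_\pm$ are almost doubling near $b$.

Shrink the half-disks so that their images lie in $B$. These images are connected, and they cover the complement of $\Gamma$ near $\Gamma(b)$. Both $O_+$ and $O_-$ accumulate at $\Gamma(b)$, because $Z$ is nowhere monotone. So one image lies in $O_+$ and the other in $O_-$. After reflecting the embedding if necessary, $f_\pm$ maps into $O_\pm$.

By Lemma~\ref{lem-rigid}, each map $\iota_\pm\circ f_\pm$ is conformal or anticonformal. By~\eqref{eq-twist}, for small $x$ these maps parametrize opposite sides of the same oriented arc, so they are of the same type. Therefore, for a.e.\ small $x$, the curve $\Gamma^x(b+\cdot)$ or its complex conjugate welds $(\phi_+,\phi_-)$ at $(b+x_+,b+x_-)$. This curve is tame near $0$. Theorem~\ref{thm-makarov} shows that
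\begin{equation}\label{eq-inmeasure}
-\tfrac1n\log_2\diam\Gamma^x([b-2^{-n},b+2^{-n}])\to1\quad\text{in measure for $x$ near $0$}.
\end{equation}

\noindent\textit{Step 4: removing the shift.} On $E$ the functions $k_\pm$ are linearly independent. Given such an $\be$, write $Z=Z^\perp+W_+k_++W_-k_-$, where $W$ is a nondegenerate Gaussian vector in $\BB R^2$ independent of $Z^\perp$. Condition on everything except $W$. By~\eqref{eq-inmeasure}, almost every value of $W$ for which $E$ occurs has a neighborhood on which the desired convergence holds in measure. Countably many of these neighborhoods cover all such values. This gives convergence in conditional probability on $E$, and hence the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-brownian}]
Choose a disk $U$ containing $K\cup\ol{B_1(0)}$, and take $z_1,z_2$ outside $\ol U$. Let $D'$ be the random multiple of $D$ associated with the field $\mathsf h-\mathsf h_1(0)$. Lemma~\ref{lem-typical}, Fubini's theorem and (T1) show that the measure of the $(m,\kappa)$-exceptional times of $\Gamma$, parametrized by $D'$-length, tends to zero in probability. By (S2), the same is true for the geodesic between any two points of an i.i.d.\ sequence sampled from $\mu$. Call these \emph{sample geodesics}.

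Fix $\delta>0$. By (S5), every geodesic has a neighborhood in the uniform topology whose members all lie in a single sample geodesic, apart from their end segments of length $\delta$. The space of geodesics is compact. So finitely many sample geodesics cover the middle parts of all geodesics in this way. Since $\delta$ is arbitrary, $\Theta_{m,\kappa}(D',K)\to0$ in probability.

If we restrict the supremum to geodesics shorter than the distance from $K$ to $\partial U$, we get a function of the field in $U$. By (S3), this restricted supremum also tends to zero in probability for $D_h$. Finally, every $D_h$-geodesic in $K$ splits into a bounded (random) number of such short geodesics, and each cut affects only the times within $m2^{-m}$ of it.
\end{proof}

\section{Perturbing the parameter}\label{sec-perturb}

Proposition~\ref{prop-brownian} gives no rate of convergence and concerns a single value of $\gamma$. In this section we remove both restrictions by applying it at many scales. For a geodesic arc $\eta:[0,T]\to\BB C$, let $\mcl D_n$ be the partition of $[0,T]$ into $2^n$ equal intervals.

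\begin{prop}\label{prop-ld}
For each $\zeta\in(0,1)$ there are $c>0$ and an open interval $\mcl N\ni\gamma_0$ such that the following holds for each $\gamma\in\mcl N$. Almost surely, for every geodesic arc and all large $n$,
\[
\#\{I\in\mcl D_n:|\tau(I)-n|>\zeta n\}\le2^{(1-c)n}.
\]
\end{prop}

By (L2) and (L3), there is an integer $C_0\ge1$ such that for every $\gamma$ near $\gamma_0$, a.s.\ every geodesic arc satisfies
\begin{equation}\label{eq-holder}
0\le\tau(I)\le C_0n\quad\text{for all large $n$ and all }I\in\mcl D_n.
\end{equation}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm-length}, assuming Proposition~\ref{prop-ld}]
It suffices to consider a geodesic arc $\eta$. Let $I_n(t)$ be the interval of $\mcl D_n$ which contains $t$. By Proposition~\ref{prop-ld} and the Borel--Cantelli lemma, $\|I_n(t)\|=2^{-n+o(n)}$ for a.e.\ $t$. For $z=\eta(t)$, the estimates~\eqref{eq-size} and~\eqref{eq-osc} then give $\fs_r(z)=r^{1+o(1)}$ as $r\to0$. This means that
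\[
\frac{h_r(z)}{\log r^{-1}}\to Q-\frac1\xi=\frac5{\sqrt6}-\sqrt6=-\frac1{\sqrt6}.
\]
By~\eqref{eq-loop}, $\nu(B_r(z))$ lies between $\acr(\BB A_{r/2,r}(z))$ and $\aro(\BB A_{r,2r}(z))$ for small $r$. So it equals $r^{1+o(1)}$ by~\eqref{eq-unif}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}, assuming Proposition~\ref{prop-ld}]
Fix $\zeta$, and let $\gamma\in\mcl N$. Let $\gamma'$ be another parameter, and mark the quantities associated with it by primes. We use the same field $h$ for both metrics. Set
\[
p=\xi'/\xi,\qquad q=\xi'(Q'-Q),\qquad\text{so that}\qquad\fs_r'(z)=\fs_r(z)^pr^q.
\]

\noindent\textit{Step 1: a trial path.} Let $\eta$ be a $D_h^\gamma$-geodesic arc. For $I\in\mcl D_n$, choose $z\in\eta(I)$ and let $r=\|I\|$. By~\eqref{eq-unif} for $\gamma'$ and~\eqref{eq-size} for $\gamma$, there is a loop around $\BB A_{r,2r}(z)$ whose $D_h^{\gamma'}$-length is at most $2^{-pn-q\tau(I)+o(n)}$.

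Take the connected components of the union of these loops, and fill in their bounded complementary components. The filled sets are pairwise nested or disjoint, and they cover $\eta$. Since $\eta$ is connected, one of them contains it. So one component has Euclidean diameter at least $\diam\eta$. The total $D_h^{\gamma'}$-length of the loops is therefore bounded below, uniformly in $n$. Proposition~\ref{prop-ld} and~\eqref{eq-holder} now give
\[
2^{-o(n)}\le\sum_{I\in\mcl D_n}2^{-pn-q\tau(I)}\le2^{(1-p-q)n}\big(2^{\zeta|q|n}+2^{(C_0|q|-c)n}\big).
\]
If $\gamma'$ is so close to $\gamma$ that $C_0|q|\le c$, we conclude that $p+q-1\le\zeta|q|$.
\medskip

\noindent\textit{Step 2: a differential inequality.} Let $\alpha(\gamma)=Q-1/\xi$, a continuous function by (L3). We have $p+q-1=\xi'(\alpha(\gamma')-\alpha(\gamma))$. Shrink $\mcl N$ so that $|dQ/d\gamma|\le1$ on it. Step 1 then says that for every $\gamma\in\mcl N$ and all $\gamma'$ close enough to $\gamma$, on either side,
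\[
\alpha(\gamma')-\alpha(\gamma)\le\zeta|\gamma'-\gamma|.
\]
By continuity, $\alpha(\gamma)-\zeta\gamma$ is nonincreasing on $\mcl N$ and $\alpha(\gamma)+\zeta\gamma$ is nondecreasing. So $\alpha$ is $\zeta$-Lipschitz on $\mcl N$. As $\zeta$ is arbitrary, $\alpha(\gamma)=-1/\sqrt6+o(\gamma-\gamma_0)$. Hence
\[
d_\gamma=\gamma\big(Q-\alpha(\gamma)\big)=2+\frac{\gamma^2}2+\frac\gamma{\sqrt6}+o(\gamma-\gamma_0).
\]
The derivative at $\gamma_0=4/\sqrt6$ is $5/\sqrt6$. Since $d\mathbf c/d\gamma=15/\sqrt6$ at $\gamma_0$, we also get $d_\gamma=4+\mathbf c/3+o(\mathbf c)$.
\end{proof}

\subsection{Comparing Euclidean scales with length scales}

It remains to prove Proposition~\ref{prop-ld}. Write $\tau_k=\tau(I_k(t))$, which is nondecreasing in $k$. Given $n$ and $t$, put $n'=2C_0n$ and let $w\in4^{-n'}\BB Z^2$ be nearest to $\eta(t)$. We call $j\le n'$ an \emph{$A$-regular scale} if $\BB A_j:=\BB A_{2^{-j},2^{1-j}}(w)$ is small and $A$-regular. For large $n$,
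\begin{equation}\label{eq-position}
\eta(I_k(t))\subset B_{2^{-j}}(w)\ \text{ if }j\le\tau_k-1,\qquad\eta(I_k(t))\text{ crosses }\BB A_j\ \text{ if }j\ge\tau_k+3.
\end{equation}

On the space of length metrics which induce the Euclidean topology, $\acr(\BB A)$ is continuous and $\aro(\BB A)$ is upper semicontinuous. For the latter, replace the short pieces of a loop by almost minimal paths for the nearby metric. So by (L3), for each $p>0$ we can choose $A$ such that an annulus is $A$-regular with probability at least $1-p$ for all $\gamma$ near $\gamma_0$.

\begin{lem}\label{lem-scales}
For each $\kappa>0$ there is $L\ge1$ such that for each $\gamma$ in some neighborhood of $\gamma_0$, the following holds a.s.\ for every geodesic arc, all large $n$ and all $t$.
\begin{enumerate}[(i)]
\item $\sum_{k<n}(\tau_{k+1}-\tau_k-L)^+\le\kappa n$.
\item If $\mcl J\subset\BB Z$ and $\#\mcl J\le n/L$, then at most $\kappa n$ values of $k\le n$ satisfy $\lfloor\tau_k\rfloor\in\mcl J$.
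\end{enumerate}
\end{lem}

\begin{proof}
Let $\delta\in(0,\kappa/2)$ be small. By Lemma~\ref{lem-most}, we can choose $A$ so that at most $\delta n$ scales in $[1,n']$ are not $A$-regular.

By~\eqref{eq-position} and Lemma~\ref{lem-count}, the number of regular scales in $[\tau_k+3,\tau_{k+1}-1]$ is bounded in terms of $A$. This gives (i) if $L$ is large.

For (ii), let $\mcl J'\subset[1,n']$ consist of the irregular scales and the scales within distance $4$ of $\mcl J$. Then $\#\mcl J'\le(\delta+9/L)n$. Consider a maximal run of consecutive elements of $\mcl J'$ which contains some $\lfloor\tau_k\rfloor\in\mcl J$ with $k\le n$. There are at most $n/L$ such runs. Unless the run starts at $1$, it is flanked by regular scales $j<j'$. By~\eqref{eq-position} and~\eqref{eq-loop},
\[
A^{-1}\fs_{2^{-j'}}(w)\le T2^{-k}\le A\,\fs_{2^{-j}}(w).
\]
So the number of values of $k$ attached to this run is at most
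\[
1+2\log_2A+C\sum_{j\le i<j'}\big(1+|h_{2^{-i}}(w)-h_{2^{-i-1}}(w)|\big).
\]
For a run which starts at $1$, the same bound holds with $j=0$, up to an additive $O(1)$. Also, only $O(1)$ values of $k$ have $\tau_k<1$. We sum over the runs and use~\eqref{eq-chi} and the Cauchy--Schwarz inequality. The total is at most
\[
(1+2\log_2A)\,n/L+Cn\sqrt{\delta+9/L}+O(1),
\]
where $C$ does not depend on $\delta$, $A$ or $L$. We take $\delta$ small and then $L$ large.
\end{proof}

\subsection{Most length scales are good}

Call $I\in\mcl D_k$ \emph{$(m,\kappa)$-good} if all but a fraction $4\kappa$ of the intervals $J\in\mcl D_{k+m}$ contained in $I$ satisfy
\begin{equation}\label{eq-good}
|\tau(J)-\tau(I)-m|\le2\kappa m.
\end{equation}

\begin{lem}\label{lem-good}
For each $\kappa>0$ there is $m$ such that for each $\gamma$ in some neighborhood of $\gamma_0$, the following holds a.s.\ for every geodesic arc, all large $n$ and all $t$. The interval $I_k(t)$ is $(m,\kappa)$-good for all but at most $2\kappa n$ values of $k\le n$.
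\end{lem}

\begin{proof}
Let $L$ be as in Lemma~\ref{lem-scales}, and put $\delta=1/(8C_0L)$.
\medskip

\noindent\textit{Step 1: discarding the center.} Lemma~\ref{lem-most} only applies to events which do not depend on the field very close to $w$. We therefore first show that the geodesic spends little time there. Choose $A$ so that at most $\delta n'$ scales in $[1,n']$ are not $A$-regular. Let $M\ge30$, and say that $j\le C_0n$ is \emph{shielded} if $[j+4,j+M]$ contains at least $M/2$ regular scales. By double counting, at most $3\delta n'$ scales in $[1,C_0n]$ are not shielded.

Suppose that $j=\lfloor\tau_k\rfloor$ is shielded. Let $I^\circ\subset I_k(t)$ be the interval between the first and last visits of $\eta|_{I_k(t)}$ to $\ol{B_{2^{-j-M}}(w)}$. By~\eqref{eq-position} and Lemma~\ref{lem-count}, we can fix $M=M(A,\kappa)$ so that
\begin{equation}\label{eq-center}
|I^\circ|\le\kappa|I_k(t)|.
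\end{equation}

\noindent\textit{Step 2: a likely event at the unit scale.} Let $V=\BB A_{2^{-M-1},4}(0)$ and $K=\ol{\BB A_{2^{-M},2}(0)}$. For $\Lambda\ge2$ and $m\in\BB N$, let $E$ be the event that both of the following hold.
\begin{enumerate}
\item $\acr(\BB A_{1/16,1/8}(0))>1/\Lambda$, $\aro(\BB A_{2,3}(0))<\Lambda$ and $D_h(K,\partial V)>1/\Lambda$.
\item For every geodesic in $K$ of length at most $1/\Lambda$, the $(m,\kappa)$-exceptional times have measure less than $\kappa\Lambda^{-3}$.
\end{enumerate}
On the first condition, the geodesics in the second condition are determined by the internal metric of $V$. So $E$ is local to $V$.

Let $p=p(V,\delta)$ be as in Lemma~\ref{lem-most}. By Proposition~\ref{prop-brownian}, we can choose $\Lambda$ and then $m$ so that for $\gamma=\gamma_0$, with probability greater than $1-p$, the first condition holds and $\Theta_{m,\kappa}(D_h,K)<\kappa\Lambda^{-3}$. We may also require that $m\ge\Lambda\vee\kappa^{-1}$ and $3\Lambda^22^{-m}\le\kappa$.

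The function $\Theta_{m,\kappa}(\cdot,K)$ is upper semicontinuous. Indeed, suppose that $D^i\to D$ locally uniformly and that $\sigma^i$ is a $D^i$-geodesic in $K$. Along a subsequence, $\sigma^i$ converges uniformly to a $D$-geodesic $\sigma$. A time which is exceptional for infinitely many terms of this subsequence is exceptional for $\sigma$, and Fatou's lemma gives the claim. The conditions of the previous paragraph are therefore open. By (L3), $\BB P[E]\ge1-p$ for all $\gamma$ near $\gamma_0$.
\medskip

\noindent\textit{Step 3: conclusion.} Let $\mcl J$ be the set of $j\in[1,C_0n]$ which are not shielded, or for which $h^{w,2^{-j}}$ does not satisfy $E$. By Lemma~\ref{lem-most}, $\#\mcl J\le4\delta n'=n/L$. In view of Lemma~\ref{lem-scales}(ii), it suffices to show that $I_k(t)$ is good whenever $k$ is large and $j=\lfloor\tau_k\rfloor\notin\mcl J$.

Pass to the coordinates and the metric of $h^{w,2^{-j}}$. The rescaled curve $\eta|_{I_k(t)}$ has diameter in $(1/2,1]$, lies in $\ol{B_2(0)}$, and crosses $\BB A_{1/16,1/8}(0)$. By the first condition and~\eqref{eq-loop}, its length $T'$ is between $1/\Lambda$ and $\Lambda$. In particular, the intervals $J\in\mcl D_{k+m}$ have rescaled length between $2^{-m}/m$ and $m2^{-m}$.

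Outside $I^\circ$ the curve lies in $K$, and we cut this part into at most $2\Lambda^2$ geodesics of length at most $1/\Lambda$. Their exceptional times have total measure at most $2\kappa/\Lambda\le2\kappa T'$. If $J$ lies in one piece and violates~\eqref{eq-good}, then $|\tau(J)-j-m|\ge\kappa m$, so all times in $J$ are exceptional. At most $3\Lambda^2\le\kappa2^m$ intervals $J$ straddle a cut. Together with~\eqref{eq-center}, this shows that the fraction of intervals which violate~\eqref{eq-good} is at most $4\kappa$.
\end{proof}

The last step is a martingale argument, in the spirit of the local entropy averages of Hochman and Shmerkin~\cite{HS}.

\begin{proof}[Proof of Proposition~\ref{prop-ld}]
Let $L$ be given by Lemma~\ref{lem-scales} with $\zeta/10$ in place of $\kappa$. Put $\kappa=\zeta/(20L)$, and take $m$ from Lemma~\ref{lem-good}. Fix $\gamma$ in both neighborhoods, a realization of $h$, and a geodesic arc. Let $t$ be uniform in $[0,T]$.

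Let $Y_k$ be the indicator that $I_k(t)$ is good but~\eqref{eq-good} fails for $I=I_k(t)$ and $J=I_{k+m}(t)$. The variable $Y_k$ is determined by $I_{k+m}(t)$, and its conditional mean given $I_k(t)$ is at most $4\kappa$. We apply Azuma's inequality in each residue class modulo $m$. It shows that $\sum_{k<n}Y_k\le5\kappa n$, except with probability at most $2^{-cn}$, where $c=c(m,\kappa)>0$ and $n$ is large.

Suppose that $\sum_{k<n}Y_k\le5\kappa n$. By Lemma~\ref{lem-good}, we have $|\tau_{k+m}-\tau_k-m|\le2\kappa m$ for all but $7\kappa n$ values of $k<n$. The remaining increments are nonnegative, and Lemma~\ref{lem-scales}(i) bounds them from above. Thus $\Sigma_n:=\frac1m\sum_{k<n}(\tau_{k+m}-\tau_k)$ satisfies
\[
(1-9\kappa)n\le\Sigma_n\le(1+2\kappa)n+7\kappa Ln+\frac\zeta{10}(n+m).
\]
In particular, $|\Sigma_n-n|\le2\zeta n/3$ for large $n$. The sum telescopes, so $\tau_n-\tau_m\le\Sigma_n\le\tau_{n+m}-\tau_0$. Applying these bounds with $n$ and with $n-m$ gives $|\tau_n-n|\le\zeta n$, except with probability at most $2^{-cn}$ for a smaller $c>0$. This is the assertion of the proposition.
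\end{proof}

\end{document}
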